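# Growth and Hilbert Series of Noetherian Nichols Algebras over Groups and Coquasi-Hopf Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Noetherian Nichols algebra of a complex semisimple Yetter–Drinfeld module over an arbitrary group has a rational Hilbert series and finite, integral Gelfand–Kirillov dimension. The same holds over every finite group with an arbitrary 3-cocycle, and over every weakly group-theoretical coquasi-Hopf algebra. The essential case is that of a simple module, where reflections give no information. We show that if the simple highest weight modules of a Nichols algebra over such a coquasi-Hopf algebra are finitely presented, then their decomposition matrix satisfies a linear differential equation with rational coefficients. This excludes intermediate growth. No classification of groups, racks or root systems is used.

## 1. Introduction

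### 1.1. Notation

The following conventions are in force throughout.

- The base field is $\mathbb C$.
- $H$ is a finite-dimensional cosemisimple coquasi-Hopf algebra, and $\mathcal C$ is its category of finite-dimensional Yetter–Drinfeld modules. Associativity constraints are suppressed.
- $\Lambda$ is the finite set of isomorphism classes of simple objects of $\mathcal C$. We write $c$ for the braiding, $c^2_{X,Y}=c_{Y,X}c_{X,Y}$, and $\vartheta$ for the canonical ribbon twist. We fix $N\ge1$ with $\vartheta^N=\mathrm{id}$; see [EGNO, Chapters 8 and 9].
- In Sections 2–5, $V$ is a nonzero object of $\mathcal C$ and $R=\mathcal B(V)$. Its Hilbert series is $h_R(x)=\sum_n(\dim R_n)x^n$.

We say that $H$ has *finite braid images* if the braid group acts on $X^{\otimes n}$ through a finite group, for all $X\in\mathcal C$ and all $n$. This holds for $(\mathbb CG,\Phi)$, where $G$ is a finite group and $\Phi$ is any 3-cocycle [ERW]. More generally, it holds whenever $\mathcal C$ is weakly group-theoretical [GN].

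### 1.2. From Cartan graphs to rank one

Reflection theory was developed over Hopf algebras by Andruskiewitsch, Heckenberger and Schneider (see [HS]) and over coquasi-Hopf algebras by Li and Liu [LL]. When the Cartan graph is finite, it factors a Nichols algebra into Nichols algebras of simple objects. Finiteness questions are thereby reduced to rank one, where the theory stops.

For diagonal braidings the rank one factors are elementary, and finite Gelfand–Kirillov dimension is equivalent to finiteness of the root system [AG]. Over non-abelian groups, rank one is the hard case. For the transpositions of $\mathbb S_6$, even infinite-dimensionality was proved only recently [AAH+].

We consider the question of whether a Noetherian Nichols algebra has finite Gelfand–Kirillov dimension. It is the analogue for Nichols algebras of the question of whether a Noetherian enveloping algebra comes from a finite-dimensional Lie algebra [SW]. We refer to [And] for background. The closest earlier work is the study of Noetherian pointed Hopf algebras by Andruskiewitsch, Heckenberger and Vendramin [AHV].

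Stephenson and Zhang [SZ] showed that Noetherian graded algebras grow subexponentially. The problem is therefore to exclude intermediate growth, which is the growth typical of affine root systems.

**Theorem A.** *(Theorem 6.1) Suppose that $H$ has finite braid images, and let $V\in\mathcal C$. If $\mathcal B(V)$ is Noetherian, then its Hilbert series is rational and its Gelfand–Kirillov dimension is a non-negative integer.*

**Theorem B.** *(Theorem 6.4) Let $V$ be a semisimple Yetter–Drinfeld module over an arbitrary group. If $\mathcal B(V)$ is left Noetherian, then its Hilbert series is rational and its Gelfand–Kirillov dimension is a non-negative integer.*

We do not prove the converse implications, and we do not treat non-semisimple modules over infinite groups.

### 1.3. A differential equation for characters

Each $\mu\in\Lambda$ has a Verma module $R\otimes\mu$, which is a Yetter–Drinfeld module over $R$. Let $\mathsf J_\mu$ be its maximal proper graded submodule and $\mathsf L_\mu$ its simple quotient. There is a unique matrix $F(x)$ over $\mathbb Z[[x]]$ such that the graded characters satisfy
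$$\operatorname{ch}\mathsf L_\mu=\sum_{\nu\in\Lambda}F_{\mu\nu}(x)\operatorname{ch}(R\otimes\nu).$$

**Theorem C.** *(Theorem 5.3) Suppose that $H$ has finite braid images and that every $\mathsf J_\mu$ is a finitely generated $R$-module. Then $xF'(x)=A(x)F(x)$ for a matrix $A(x)$ of rational functions. Consequently, either $R$ grows exponentially, or $h_R$ is rational and $R$ grows polynomially.*

The proof has three steps.

1. A Casimir operator gives $\mathbb Z/2$-graded vector spaces whose Euler characteristics are the coefficients of $F$.
2. The operator $x\,d/dx$ is realized on these spaces by a self-extension of $\mathsf L_\mu$ of degree two.
3. By purity, every such self-extension acts as a scalar plus a sum of products of first extensions through modules of higher degree. Cyclicity of the supertrace then gives a recursion, and finite generation makes the recursion finite.

Several ingredients are borrowed. The deformation of Verma modules is Jantzen's. The Casimir operator is Bespalov's braided form [Bes] of the quantum Casimir operator, and the higher homotopies are those of Shamash and Eisenbud [Eis]. The purity argument is modelled on Kazhdan–Lusztig theory [KL, BB, BGS]. It uses the sheaves of Kapranov and Schechtman [KS], which generalize those of [BFS]. The idea that graded traces satisfy differential equations appears, in another setting, in [KMP].

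### 1.4. Organization of the paper

Section 2 collects the results that we quote. Section 3 treats highest weight modules and their deformation. Section 4 proves the purity statement, and Section 5 derives the differential equation. Section 6 deduces Theorems A and B.

## 2. Preliminaries

### 2.1. Noetherian Nichols algebras

The algebra $R$ is associative only in $\mathcal C$, so we formulate the chain condition there.

**Definition 2.1.** $R$ is *Noetherian* if, for every $X\in\mathcal C$, every graded $R$-submodule of $R\otimes X$ in $\mathcal C$ is finitely generated.

If $H$ is a Hopf algebra, this holds whenever the ring $R$ is left Noetherian.

**Lemma 2.2.** *If $R$ is Noetherian, then $h_R$ converges for $|x|<1$.*

*Proof.* Put $X=\bigoplus_{\mu\in\Lambda}\mu$. The graded endomorphism algebra of the $R$-module $R\otimes X$ is
$$\Gamma=\bigoplus_n\operatorname{Hom}_{\mathcal C}(X,R_n\otimes X).$$
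Its graded right ideals correspond to the graded submodules of $R\otimes X$. Thus $\Gamma$ is a locally finite, $\mathbb N_0$-graded, right Noetherian algebra. Such algebras have subexponential growth [SZ]. Finally, $\dim\Gamma_n$ is at least the length of $R_n$ in $\mathcal C$. ∎

### 2.2. Integral power series

We use two classical facts about a series $h\in\mathbb Z[[x]]$ that converges for $|x|<1$.

- By the Pólya–Carlson theorem [Car], $h$ is rational or has the unit circle as a natural boundary.
- If $h$ is rational, then its poles are roots of unity, by the theorems of Fatou and Kronecker. If moreover $h=h_R$, then $\operatorname{GKdim}R$ is the order of the pole at $1$.

### 2.3. Perverse sheaves attached to graded bialgebras

Stratify $\operatorname{Sym}^n\mathbb C$ by multiplicities. The stratum of type $(n_1,\dots,n_k)$ has dimension $k$. We call the complement of the open stratum the *boundary*.

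Let $B$ be a connected $\mathbb N_0$-graded bialgebra in a semisimple braided category. Kapranov and Schechtman [KS, Section 3] construct perverse sheaves $\mathcal F_n(B)$ on $\operatorname{Sym}^n\mathbb C$, with values in that category. They are functorial in $B$ and have the following properties.

- **(KS1)** Near a point of type $(n_1,\dots,n_k)$, the sheaf $\mathcal F_n(B)$ is the external product of the $\mathcal F_{n_i}(B)$ near points of type $(n_i)$. On the open stratum it is the shifted local system given by the braid group action on $B_1^{\otimes n}$. (Sign conventions play no role below.)
- **(KS2)** At a point of type $(n)$, the stalk in degree $-j$ is $\operatorname{Tor}^B_j(\mathbf 1,\mathbf 1)_n$, and the costalk in degree $j$ is $\operatorname{Cotor}_B^j(\mathbf 1,\mathbf 1)_n$.
- **(KS3)** $\mathcal F_n(B)$ is represented, functorially in $B$, by a complex of sheaves whose stalks are finite sums of tensor products of homogeneous components of $B$.

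We regard these as ordinary perverse sheaves by taking the sum of the multiplicity spaces of all simple objects.

We also recall a criterion from [BBD]. Let $Z$ be a closed union of strata. A perverse sheaf has no nonzero quotient supported on $Z$ if and only if, along every stratum $S\subseteq Z$, its stalks vanish in degree $-\dim S$. Dually, it has no nonzero subobject supported on $Z$ if and only if its costalks at the points of every such $S$ vanish in degree $\dim S$.

## 3. Highest weight Yetter–Drinfeld modules

This section sets up a highest weight category for $R$, a one-parameter deformation of it, and a central operator.

### 3.1. The category and its deformation

Let $\mathcal O$ be the category of graded Yetter–Drinfeld modules $X=\bigoplus_{n\ge0}X_n$ over $R$, with all $X_n\in\mathcal C$. Morphisms have degree zero. Put
$$P(X)={}^{\operatorname{co}R}X,\qquad Q(X)=X/R^+X.$$

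To deform $\mathcal O$, extend scalars in $\mathcal C$ to $\mathbb C[[\tau]]$ and consider $\mathbb Z^2$-graded objects. Multiply the braiding of an object of bidegree $(n,s)$ with one of bidegree $(n',s')$ by $e^{-\tau sn'}$. The result is a braided category, with twist $e^{-\tau ns}\vartheta$ in bidegree $(n,s)$. With $R_n$ placed in bidegree $(n,0)$, the algebra $R$ remains a Hopf algebra in it.

Let $\mathcal O^\tau$ be the category of Yetter–Drinfeld modules over $R$ in this category that lie in the bidegrees $(n,1)$, $n\ge0$, and have finitely generated components. Then $\mathcal O$ is the full subcategory of $\mathcal O^\tau$ on which $\tau=0$.

A *weight* is a pair $\kappa=(\mu,n)\in\Lambda\times\mathbb N_0$. We view it as the object $\mu$ placed in degree $|\kappa|=n$.

The forgetful functor to $R$-comodules has the exact left adjoint $Y\mapsto R\otimes Y$, with the regular action. The forgetful functor to $R$-modules has the right adjoint $Y\mapsto R\otimes Y$, with the regular coaction; see [Bes]. Applying these adjoints to $\kappa$, with its trivial structures, gives objects $\mathsf M_\kappa,\mathsf W_\kappa\in\mathcal O$ such that
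$$\operatorname{Hom}(\mathsf M_\kappa,X)=\operatorname{Hom}(\kappa,P(X)),\qquad \operatorname{Hom}(X,\mathsf W_\kappa)=\operatorname{Hom}(Q(X),\kappa).\tag{3.1}$$
The same construction gives $\mathbb C[[\tau]]$-free lifts $\mathsf M^\tau_\kappa,\mathsf W^\tau_\kappa\in\mathcal O^\tau$, and a canonical morphism $\sigma:\mathsf M^\tau_\kappa\to\mathsf W^\tau_\kappa$.

Let $\mathsf J_\kappa$ and $\mathsf L_\kappa$ be the kernel and image of $\sigma$ modulo $\tau$. Then $P(\mathsf L_\kappa)=Q(\mathsf L_\kappa)=\kappa$. The lowest nonzero component of any object consists of coinvariants, so the $\mathsf L_\kappa$ are exactly the simple objects of $\mathcal O$. We abbreviate $(\mu,0)$ to $\mu$ in subscripts.

For each $n$, every object of $\mathcal O$ has a finite filtration whose quotients are either simple or concentrated in degrees greater than $n$. Composition multiplicities are therefore defined. Put
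$$C_{\mu\nu}(x)=\sum_n[\mathsf W_\mu:\mathsf L_{(\nu,n)}]\,x^n .$$
Then $C(0)$ is the identity matrix, and $F=C^{-1}$. Since $\mathsf L_{\mathbf 1}=\mathbf 1$, we have
$$h_R(x)^{-1}=\sum_{\nu\in\Lambda}F_{\mathbf 1\nu}(x)\dim\nu.\tag{3.2}$$

### 3.2. The Casimir operator

**Lemma 3.1.** *There is a natural endomorphism $Z$ of the identity functor of $\mathcal O^\tau$ that acts on $\mathsf M^\tau_\kappa$ and $\mathsf W^\tau_\kappa$ by $e^{N\tau|\kappa|}$. On $\mathcal O$ it commutes with shifts of the degree.*

*Proof.* Let $X\in\mathcal O^\tau$ have action $a$ and coaction $\delta$. Write $m$ and $\mathcal S$ for the multiplication and antipode of $R$. Put
$$\Omega_0=a(\mathcal S\otimes\mathrm{id})\delta,\qquad \Omega=\vartheta_X^{-1}\Omega_0,$$
where $\vartheta_X$ is the deformed twist. Let $f:V\otimes X\to X$ and $e:X\to V\otimes X$ be the degree one parts of $a$ and $\delta$. Since $V$ is primitive, the Yetter–Drinfeld condition gives
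$$\delta f=\Big[m\otimes\mathrm{id}+(\mathrm{id}\otimes f)(c_{V,R}\otimes\mathrm{id})-(m\otimes\mathrm{id})(\mathrm{id}\otimes c^2_{V,X})(c_{V,R}\otimes\mathrm{id})\Big](\mathrm{id}_V\otimes\delta).$$
Apply $a(\mathcal S\otimes\mathrm{id})$, and use $\mathcal Sm=m(\mathcal S\otimes\mathcal S)c$ and $\mathcal S|_V=-\mathrm{id}$. The first two terms cancel. The third gives
$$\Omega_0f=f\big(\mathrm{id}\otimes a(\mathcal S\otimes\mathrm{id})\big)c^2_{V,R\otimes X}(\mathrm{id}\otimes\delta)=f(\mathrm{id}\otimes\Omega_0)c^2_{V,X}.$$
Since $\vartheta_{V\otimes X}=(\vartheta_V\otimes\vartheta_X)c^2_{V,X}$, it follows that $\Omega f=f(\vartheta_V^{-1}\otimes\Omega)$.

The Yetter–Drinfeld condition and the definition of $\Omega$ are unchanged when all arrows are reversed. Hence also $e\Omega=(\vartheta_V^{-1}\otimes\Omega)e$.

Thus $Z=\Omega^N$ commutes with $f$ and $e$. The Nichols algebra is generated and cogenerated by $V$, so $Z$ is a morphism in $\mathcal O^\tau$. On coinvariants $\Omega_0$ is the identity, so $Z$ acts on coinvariants of degree $n$ by $e^{N\tau n}$. Endomorphisms of $\mathsf M^\tau_\kappa$ and $\mathsf W^\tau_\kappa$ are determined in degree $|\kappa|$, which gives the stated scalar. The last assertion is clear from the formula. ∎

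### 3.3. Resolutions of Verma modules

**Lemma 3.2.** *Let $\lambda=(\nu,n)$ be a weight. Then $\mathsf M^\tau_\lambda$ has a finite projective resolution $\Pi_\bullet$ in $\mathcal O^\tau$ with the following properties.*

1. *$\operatorname{Hom}(\Pi_i,X)$ is a finite sum of spaces $\operatorname{Hom}(\nu',X_{n'})$, with $\nu'\in\Lambda$ and $n'\le n-i$.*
2. *$\sum_i(-1)^i\dim\operatorname{Hom}(\Pi_i,\mathsf L_{(\mu,d)})$ is the coefficient of $x^n$ in $x^dF_{\mu\nu}(x)$.*

*Moreover, $\operatorname{Ext}^2_{\mathcal O}(\mathsf M_\lambda,\mathsf L_\lambda)=0$ and $\operatorname{Ext}^1_{\mathcal O}(\mathsf J_\lambda,\mathsf W_\lambda)=0$.*

*Proof.* Consider graded $R$-comodules in non-negative degrees. The exact functor $Y\mapsto\operatorname{Hom}(\nu,Y_n)$ is represented by $\bigoplus_{j\le n}R_j^*\otimes\nu$, with the $j$-th summand in degree $n-j$. This projective comodule maps onto $\lambda$, with kernel in degrees less than $n$. Iterating gives a finite projective resolution of $\lambda$. Extend scalars and apply the exact left adjoint $R\otimes-$. The result is a resolution $\Pi_\bullet$ satisfying (1).

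Let $\chi(X)$ be the Euler characteristic of $\operatorname{Hom}(\Pi_\bullet,X)$ for $X\in\mathcal O$. It is additive, and it vanishes on objects concentrated in degrees greater than $n$. The comodule $\mathsf W_\kappa$ is injective with socle $\kappa$, so $\chi(\mathsf W_\kappa)=\delta_{\kappa\lambda}$. Inverting the matrix $C$ gives (2).

The complex $\Pi_\bullet/\tau\Pi_\bullet$ is a projective resolution of $\mathsf M_\lambda$ in $\mathcal O$, so the first vanishing statement follows from (1). For the second, note that an extension $E$ of $\mathsf J_\lambda$ by $\mathsf W_\lambda$ has lowest component $\lambda$. By (3.1), the projection $E\to\lambda$ gives a retraction $E\to\mathsf W_\lambda$. ∎

## 4. Purity and first extensions

In this section $H$ has finite braid images. We show that morphisms $\mathsf J_\kappa\to\mathsf W_\kappa/\mathsf L_\kappa$ have semisimple image when $\mathsf J_\kappa$ is finitely generated.

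### 4.1. A lemma on intersection complexes

We use the formalism of weights for mixed Hodge modules [Sai]. The functors $f_!$ and $f^*$ do not raise weights, the functors $f_*$ and $f^!$ do not lower them, and pure modules are semisimple.

**Lemma 4.1.** *Let $\mathcal I$ be the intermediate extension to $\operatorname{Sym}^n\mathbb C$ of a local system with finite monodromy on the open stratum. Let $S$ be a boundary stratum, and put $\partial S=\overline S\setminus S$. Let*
$$0\to\mathcal I\to\mathcal E\to\mathcal Y\to0$$
*be an exact sequence of perverse sheaves, constructible for the stratification. Assume that:*

1. *$\mathcal E$ has no nonzero subobject supported on the boundary;*
2. *$\mathcal Y$ is supported on $\overline S$ and has no nonzero quotient supported on $\partial S$.*

*Then no composition factor of $\mathcal Y$ is supported on $\partial S$.*

*Proof.* After adding the same direct summand to $\mathcal I$ and $\mathcal E$, we may assume that the local system is defined over $\mathbb Q$. Then $\mathcal I$ underlies a pure Hodge module, of weight $w$ say.

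The costalks of $\mathcal I$ are pure, by the usual argument with cones [KL]. Indeed, near a point of type $(n_1,\dots,n_k)$, the complex $\mathcal I$ is isomorphic to an intersection complex $\mathcal I'$ near the origin of $\prod_i\operatorname{Sym}^{n_i}\mathbb C$. The local system of $\mathcal I'$ lives on the product of the open strata and has finite monodromy. Dilations preserve the strata and contract the product to the origin. Hence the natural map from the costalk of $\mathcal I'$ at the origin to $R\Gamma_c(\mathcal I')$ is an isomorphism. Its source has weights at least $w$, and its target has weights at most $w$.

Let $j:U\to\operatorname{Sym}^n\mathbb C$ be the complement of $\partial S$, and let $i:S\to U$ be the closed embedding. The perverse cohomology of $i^!j^*\mathcal I$ begins in degree one. By purity of the costalks, $\mathcal K={}^pH^1(i^!j^*\mathcal I)$ is pure of weight $w+1$. Adjunction gives an extension of mixed Hodge modules
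$$0\to j^*\mathcal I\to\mathcal U\to i_*\mathcal K\to0.$$
Every extension by $j^*\mathcal I$ of a perverse sheaf on $S$ is a pullback of this one. In particular, $j^*\mathcal E$ is its pullback along a map $j^*\mathcal Y\to i_*\mathcal K$. This map is injective by (1), so $j^*\mathcal E\subseteq\mathcal U$.

By (1) and (2), $\mathcal E$ has no nonzero subobject or quotient supported on $\partial S$. Intermediate extension preserves injections, so
$$\mathcal E=j_{!*}j^*\mathcal E\subseteq j_{!*}\mathcal U.$$
The module $j_{!*}\mathcal U$ has only the weights $w$ and $w+1$, and both graded pieces are semisimple. Each of its composition factors is therefore a subobject or a quotient. Hence none of them is supported on $\partial S$. ∎

### 4.2. Consequences for highest weight modules

**Proposition 4.2.** *Let $\kappa$ and $\lambda$ be weights.*

1. *Every morphism $\mathsf M_\lambda\to\mathsf W_\kappa/\mathsf L_\kappa$ factors through $\mathsf L_\lambda$.*
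2. *Every morphism $\mathsf J_\kappa\to\mathsf W_\lambda$ has image in $\mathsf L_\lambda$.*

*Proof.* We may assume that $\kappa=(\mu,0)$, that $j=|\lambda|\ge1$, and that the morphism is nonzero.

**Step 1: sheaves attached to modules.** For $X\in\mathcal O$, let $B=T(X)\#R$ be the bosonization of the tensor algebra of $X$. Give $X_d$ the degree $d+1$, so that $B$ is a connected graded bialgebra. It has an auxiliary grading by the number of factors from $X$, and we regard it as a bialgebra in graded objects of $\mathcal C$. Its parts of auxiliary degree zero and one are $R$ and $X\otimes R$.

Let $\mathcal G_n(X)$ be the part of $\mathcal F_{n+1}(B)$ of auxiliary degree one. By (KS3), $\mathcal G_n$ is an exact functor.

In auxiliary degree zero, the indecomposables and the primitives of $B$ both equal $V$. In auxiliary degree one they are $Q(X)$ and $P(X)$. Let $S_d\subseteq\operatorname{Sym}^{n+1}\mathbb C$ be the stratum of type $(d+1,1,\dots,1)$, for $0\le d\le n$. By (KS1) and (KS2), the following hold for every stratum $S$.

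- The stalk of $\mathcal G_n(X)$ in degree $-\dim S$ is nonzero along $S$ if and only if $S=S_d$ for some $d$ with $Q(X)_d\ne0$.
- The costalk of $\mathcal G_n(X)$ in degree $\dim S$ is nonzero along $S$ if and only if $S=S_d$ for some $d$ with $P(X)_d\ne0$.

In particular, $\mathcal G_n(\mathsf L_\kappa)$ is an intermediate extension from the open stratum. Its local system comes from $(V\oplus\mu)^{\otimes(n+1)}$, so it has finite monodromy. Also, if $X$ lies in degrees at least $j$ and $n\geq j$, then $\mathcal G_n(X)$ is supported on $\overline{S_j}$.

**Step 2: proof of (1).** Let $Y$ be the image of the morphism, and let $E\subseteq\mathsf W_\kappa$ be the preimage of $Y$. Then $P(E)=\kappa$ and $Q(Y)=\lambda$. For $n>j$, Step 1 shows that
$$0\to\mathcal G_n(\mathsf L_\kappa)\to\mathcal G_n(E)\to\mathcal G_n(Y)\to0$$
satisfies the hypotheses of Lemma 4.1 with $S=S_j$. Since $S_n\subseteq\partial S_j$, the sheaf $\mathcal G_n(Y)$ has no nonzero subobject supported on $S_n$. Thus $P(Y)_n=0$ for all $n>j$.

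Every nonzero submodule of $Y$ therefore contains $Y_j=\lambda$, which generates $Y$. Hence $Y\cong\mathsf L_\lambda$.

**Step 3: proof of (2).** Let $Y$ be the image of the morphism, and let $E$ be the quotient of $\mathsf M_\kappa$ by its kernel. There is an exact sequence $0\to Y\to E\to\mathsf L_\kappa\to0$, with $Q(E)=\kappa$ and $P(Y)=\lambda$. Apply $\mathcal G_n$, then Verdier duality, then Lemma 4.1. We obtain $Q(Y)_n=0$ for all $n>j$. So $Y$ is generated by $\lambda$, that is, $Y=\mathsf L_\lambda$. ∎

Put
$$E_\kappa=\operatorname{Hom}_{\mathcal O}(\mathsf J_\kappa,\mathsf W_\kappa/\mathsf L_\kappa).$$

**Corollary 4.3.** *Suppose that $\mathsf J_\kappa$ is a finitely generated $R$-module. Then $E_\kappa$ is finite-dimensional. The image of each of its elements is a finite direct sum of modules $\mathsf L_\lambda$ with $|\lambda|>|\kappa|$.*

*Proof.* A morphism is determined on a finite-dimensional generating subobject, which proves the first claim.

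Let $Y\neq0$ be such an image, and let $\lambda$ be a simple summand of its lowest component. Inclusion and projection give morphisms $\mathsf M_\lambda\to Y\to\mathsf W_\lambda$ whose composite is the canonical one. By Proposition 4.2, they induce maps $\mathsf L_\lambda\to Y\to\mathsf L_\lambda$ whose composite is the identity. So $\mathsf L_\lambda$ is a direct summand of $Y$. The same argument applies to a complement. The process stops because $Q(Y)$ is finite-dimensional. ∎

## 5. The differential equation

We now realize the coefficients of $F$ as Euler characteristics of spaces on which extensions act, and compute the traces of these actions.

### 5.1. Periodic complexes

Let $\mathcal N\subseteq\mathcal O$ be the full subcategory on which $Z=\mathrm{id}$. It is closed under subquotients and finite direct sums, so it is abelian. By Lemma 3.1 it contains all $\mathsf M_\kappa$ and $\mathsf W_\kappa$.

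Fix a weight $\lambda$. Let $(\Pi_\bullet,d_0)$ be the resolution of Lemma 3.2, and put $\Pi=\bigoplus_i\Pi_i$. The natural endomorphism $z=Z-e^{N\tau|\lambda|}$ kills $\mathsf M^\tau_\lambda$, so $z=d_0d_1+d_1d_0$ for a homotopy $d_1$.

As in [Eis, Theorem 7.1], there are maps $d_j$ of homological degree $2j-1$ such that $\sum_{i+j=k}d_id_j=0$ for all $k\ge2$. Indeed, at stage $k$ the sum $\sum_{0<i<k}d_id_{k-i}$ is a chain map of positive homological degree. It is null-homotopic because $\Pi_\bullet$ is a projective resolution. The finite sum $D=\sum_jd_j$ is therefore an odd endomorphism of $\Pi$ with
$$D^2=Z-e^{N\tau|\lambda|}.\tag{5.1}$$

For $X\in\mathcal N$, the map $\varphi\mapsto\varphi D$ is a differential on the finite-dimensional $\mathbb Z/2$-graded space $\operatorname{Hom}(\Pi,X)$. Let $\Psi_\lambda(X)$ be its cohomology. By Lemma 3.2,
$$\operatorname{sdim}\Psi_{(\nu,n)}(\mathsf L_{(\mu,d)})=[x^n]\,x^dF_{\mu\nu}(x),\qquad \Psi_{(\nu,n)}(\mathsf L_{(\mu,d)})=0\ \text{ for }d>n.\tag{5.2}$$

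The functor $\operatorname{Hom}(\Pi,-)$ is exact, so short exact sequences in $\mathcal N$ have natural odd connecting maps. Consequently the Yoneda groups $\operatorname{Ext}^i_{\mathcal N}$ act on the spaces $\Psi_\lambda(X)$, linearly and compatibly with Yoneda products.

For $g\in E_\kappa$, define $\alpha_g\in\operatorname{Ext}^2_{\mathcal N}(\mathsf L_\kappa,\mathsf L_\kappa)$ by joining the two sequences
$$0\to\mathsf J_\kappa\to\mathsf M_\kappa\to\mathsf L_\kappa\to0,\qquad 0\to\mathsf L_\kappa\to\mathsf W_\kappa\to\mathsf W_\kappa/\mathsf L_\kappa\to0$$
along $g$. The class $\alpha_g$ depends linearly on $g$.

### 5.2. The action of self-extensions

Let $\mathsf J^\tau_\kappa=\sigma^{-1}(\tau\mathsf W^\tau_\kappa)$, so that $\mathsf J_\kappa=\mathsf J^\tau_\kappa/\tau\mathsf M^\tau_\kappa$. The map $\tau^{-1}\sigma:\mathsf J^\tau_\kappa\to\mathsf W^\tau_\kappa$ induces an element $g_\kappa\in E_\kappa$.

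**Lemma 5.1.** *The class $\alpha_{g_\kappa}$ acts on $\Psi_\lambda(\mathsf L_\kappa)$ as the scalar $N(|\kappa|-|\lambda|)$.*

*Proof.* Let $\varphi:\Pi\to\mathsf L_\kappa$ be a cycle, and lift it to $\tilde\varphi:\Pi\to\mathsf M^\tau_\kappa$. Then $\tilde\varphi D$ takes values in $\mathsf J^\tau_\kappa$. Its image in $\operatorname{Hom}(\Pi,\mathsf J_\kappa)$ represents the first connecting map applied to $\varphi$.

The composite of this image with $g_\kappa$ lifts to $\mathsf W_\kappa$ as $\tau^{-1}\sigma\tilde\varphi D$ modulo $\tau$. The second connecting map is computed by composing this lift with $D$. By (5.1) and Lemma 3.1, the result is
$$\tau^{-1}\sigma\tilde\varphi D^2=\frac{e^{N\tau|\kappa|}-e^{N\tau|\lambda|}}{\tau}\,\sigma\tilde\varphi\equiv N(|\kappa|-|\lambda|)\,\varphi\pmod\tau .\qquad∎$$

**Lemma 5.2.** *Let $\alpha\in\operatorname{Ext}^2_{\mathcal N}(\mathsf L_\kappa,\mathsf L_\kappa)$. There are $g\in E_\kappa$ and $b\in\mathbb C$ such that $\alpha$ acts on $\Psi_\lambda(\mathsf L_\kappa)$ as $\alpha_g+b$ for every $\lambda$. This remains true, with the same $b$, when $\kappa$, $\alpha$ and $g$ are shifted by any $d\ge0$.*

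*Proof.* By the two vanishing statements in Lemma 3.2, both connecting maps
$$E_\kappa\longrightarrow\operatorname{Ext}^1_{\mathcal O}(\mathsf J_\kappa,\mathsf L_\kappa)\longrightarrow\operatorname{Ext}^2_{\mathcal O}(\mathsf L_\kappa,\mathsf L_\kappa)$$
are surjective. Choose $g$ such that $\alpha-\alpha_g$ becomes zero in $\mathcal O$.

Write $\alpha-\alpha_g$ as the product of two extensions in $\mathcal N$,
$$0\to\mathsf L_\kappa\to X_1\to X\to0,\qquad 0\to X\to X_0\to\mathsf L_\kappa\to0.$$
Since the product vanishes in $\mathcal O$, there is an object $Y\in\mathcal O$ that contains $X_1$ and satisfies $Y/\mathsf L_\kappa=X_0$, compatibly with $X$. The endomorphism $Z-1$ of $Y$ vanishes on $X_1$ and on $Y/\mathsf L_\kappa$. It is therefore given by a map $\mathsf L_\kappa=Y/X_1\to\mathsf L_\kappa$, that is, by a scalar $b$.

Lift a cycle $\varphi:\Pi\to\mathsf L_\kappa$ to $\tilde\varphi:\Pi\to Y$. Then $\tilde\varphi D$ takes values in $X_1$, and it lifts the image of $\varphi$ under the first connecting map. Thus $\alpha-\alpha_g$ sends $\varphi$ to $\tilde\varphi D^2=(Z-1)\tilde\varphi=b\varphi$.

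Neither $g$ nor $Y$ depends on $\lambda$. Shifting $Y$ proves the last assertion. ∎

### 5.3. The recursion for traces

**Theorem 5.3.** *Suppose that $H$ has finite braid images and that $\mathsf J_\mu$ is a finitely generated $R$-module for every $\mu\in\Lambda$.*

1. *There is a matrix $A(x)$ over $\mathbb C(x)$ such that $xF'=AF$.*
2. *If $h_R$ converges for $|x|<1$, then $h_R$ is rational and $\operatorname{GKdim}R\in\mathbb N_0$.*

*Proof.* (1) By Corollary 4.3, each $E_\mu$ is finite-dimensional. Let $g_1,\dots,g_s$ be the union of bases of these finitely many spaces.

Fix $\lambda=(\nu,n)$. For $g\in E_\mu$ and $d\ge0$, let $t_d(g)$ be the supertrace on $\Psi_\lambda(\mathsf L_{(\mu,d)})$ of the shift of $\alpha_g$ by $d$. By (5.2), $t_d=0$ for $d>n$.

By Corollary 4.3, $g$ factors through a finite sum $\bigoplus_k\mathsf L_{\kappa_k}$ with all $|\kappa_k|\ge1$. Hence
$$\alpha_g=\sum_k\eta_k\xi_k,\qquad \xi_k\in\operatorname{Ext}^1_{\mathcal N}(\mathsf L_\mu,\mathsf L_{\kappa_k}),\quad \eta_k\in\operatorname{Ext}^1_{\mathcal N}(\mathsf L_{\kappa_k},\mathsf L_\mu).$$
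These classes act by odd maps, so $\operatorname{str}(\eta_k\xi_k)=-\operatorname{str}(\xi_k\eta_k)$. The class $\xi_k\eta_k$ is a self-extension of $\mathsf L_{\kappa_k}$, and we apply Lemma 5.2 to it.

Carry this out once for each $g_i$. Using (5.2), we obtain finitely many constants $u_{ije}$ and $v_{i\mu e}$, with $e\ge1$, such that for all $d\ge0$
$$t_d(g_i)=\sum_{j,e}u_{ije}\,t_{d+e}(g_j)+\sum_{\mu,e}v_{i\mu e}\,[x^n]\,x^{d+e}F_{\mu\nu}(x).\tag{5.3}$$
These constants depend neither on $d$ nor on $\lambda$.

Let $\mathsf u(x)$ and $\mathsf v(x)$ be the polynomial matrices with entries $\sum_eu_{ije}x^e$ and $\sum_ev_{i\mu e}x^e$. Since $\mathsf u(0)=0$, the matrix $1-\mathsf u$ is invertible, both over $\mathbb C(x)$ and over $\mathbb C[[x]]$. Iterating (5.3) until $d>n$ gives
$$t_0(g_i)=[x^n]\big((1-\mathsf u)^{-1}\mathsf vF\big)_{i\nu}.$$

Now write the element $g_\mu$ of Lemma 5.1 as $\sum_i\mathsf w_{\mu i}\,g_i$. That lemma gives
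$$t_0(g_\mu)=-Nn\,[x^n]F_{\mu\nu}.$$
These identities hold for all $\nu$ and $n$. Therefore
$$xF'=-\frac1N\,\mathsf w\,(1-\mathsf u)^{-1}\mathsf v\,F.$$

(2) The matrix $C=F^{-1}$ satisfies $xC'=-CA$. Its coefficients are integers, and
$$0\le[\mathsf W_\mu:\mathsf L_{(\nu,n)}]\le\dim R_n\cdot\dim\mu,$$
so its entries converge for $|x|<1$. By the differential equation, they continue analytically across every point of the unit circle that is not a pole of $A$. By the Pólya–Carlson theorem they are rational. Hence $F$ is rational, and so is $h_R$ by (3.2). The last claim follows from Section 2.2. ∎

## 6. Applications

### 6.1. Noetherian Nichols algebras over coquasi-Hopf algebras

**Theorem 6.1.** *Suppose that $H$ has finite braid images, and let $V\in\mathcal C$. If $\mathcal B(V)$ is Noetherian, then $h_{\mathcal B(V)}$ is rational and $\operatorname{GKdim}\mathcal B(V)\in\mathbb N_0$. In particular, this holds for $H=(\mathbb CG,\Phi)$, with $G$ any finite group and $\Phi$ any 3-cocycle.*

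*Proof.* Each $\mathsf J_\mu$ is a graded submodule of $R\otimes\mu$, so it is finitely generated. Apply Lemma 2.2 and Theorem 5.3. ∎

### 6.2. Reduction to simple modules

We now pass to arbitrary groups by means of reflections. The reduction uses known techniques, including the subalgebras defined by slopes in [AAH], and we claim no novelty for it; compare [AHV]. We include a proof for completeness.

Let $G$ be a group, and let $M=(M_1,\dots,M_\theta)$ be a tuple of finite-dimensional simple Yetter–Drinfeld modules over $G$. Grade $R=\mathcal B(M)$ by $\deg M_i=\alpha_i$. Let $\ell_M$ be the logarithm of its $\mathbb N_0^\theta$-graded Hilbert series. We use the following facts. The first is in [HS, Section 6.3]. The other two are in [HS, Chapters 13 and 14] and [LL, Sections 4–7].

- **(F1)** Let $E\subseteq R$ be a graded left coideal subalgebra in ${}^G_G\mathcal{YD}$. Then $\overline R=R/E^+R$ is a coalgebra, $E=R^{\operatorname{co}\overline R}$, and $R\cong E\otimes\overline R$ as a graded left $E$-module and right $\overline R$-comodule. Symmetrically, $R$ is a free right module over every graded right coideal subalgebra in ${}^G_G\mathcal{YD}$.
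- **(F2)** We have $R\cong K_i\otimes\mathcal B(M_i)$, where $K_i=R^{\operatorname{co}\mathcal B(M_i)}$. The algebra $K_i$ vanishes in the degrees $k\alpha_i$ with $k>0$, and its component of degree $\alpha_j+k\alpha_i$ is $(\operatorname{ad}M_i)^k(M_j)$ for $j\neq i$. If these components vanish for large $k$, the reflected tuple $R_i(M)$ exists and consists of finite-dimensional simple modules. In that case $\mathcal B(R_i(M))\cong K_i\otimes\mathcal B(M_i^*)$, with $K_i$ regraded by the reflection $s_i$.
- **(F3)** Suppose that $M$ admits all reflections and has a finite Cartan graph. Let $\beta_k=s_{i_1}\cdots s_{i_{k-1}}(\alpha_{i_k})$, for $1\le k\le l$, come from a reduced expression of a longest morphism. Then $R$ contains Nichols algebras $\mathcal B(M_{\beta_k})$ of finite-dimensional simple modules of degree $\beta_k$. Multiplication identifies $\mathcal B(M_{\beta_k})\otimes\cdots\otimes\mathcal B(M_{\beta_1})$ with a graded right coideal subalgebra $E_k$, and $E_l=R$.

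**Lemma 6.2.** *If $R$ is left Noetherian, then the support of $\ell_M$ lies on finitely many rays.*

*Proof.* Let $\phi$ be a linear form on $\mathbb R^\theta$. Put
$$R_\phi=\mathbb C\oplus\bigoplus_{\phi(\alpha)>0}R_\alpha,\qquad E=\{r\in R\mid\Delta(r)\in R\otimes R_\phi\}.$$
Then $E$ is a graded left coideal subalgebra contained in $R_\phi$. Let $\pi:R\to\overline R$ be the projection in (F1).

We claim that $\overline R_\alpha=0$ whenever $\phi(\alpha)>0$. Suppose not, and take $0\ne y\in\overline R_\alpha$ with $\phi(\alpha)>0$ and minimal total degree. Minimality forces $y$ to be primitive. By (F1) there is $r\in R_\alpha$ with
$$(\mathrm{id}\otimes\pi)\Delta(r)=r\otimes1+1\otimes y.$$
Coassociativity then gives $\Delta(r)-1\otimes r\in R\otimes E$. Hence $\Delta(r)\in R\otimes R_\phi$, so $r\in E$ and $y=0$. This proves the claim.

By (F1) and the claim, the logarithm of the Hilbert series of $E$ is the part of $\ell_M$ on which $\phi>0$.

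The antipode maps $E^+R$ onto the left ideal $R\,\mathcal S(E^+)$, which is finitely generated. So $E^+R=E^+_{\le d}R$ for some $d$. By freeness, $E^+=E^+_{\le d}E$, and $E$ is a finitely generated algebra. Thus $\phi(\alpha)/|\alpha|$ is bounded away from zero on the part of the support of $\ell_M$ where $\phi>0$. Here $|\alpha|$ is the total degree.

Suppose that the support meets infinitely many rays. Choose a sequence of distinct such rays converging to a ray $\rho$. Some linear form vanishing on $\rho$ is positive on infinitely many of them. This contradicts the preceding paragraph. ∎

**Proposition 6.3.** *If $R$ is left Noetherian, then $M$ admits all reflections and its Cartan graph is finite. Moreover, every factor $\mathcal B(M_{\beta_k})$ in (F3) is left Noetherian.*

*Proof.* For a tuple $M'$, let $\mathcal L(M')$ be the set of lines through the origin that meet the support of $\ell_{M'}$. It contains the coordinate axes. By (F2), the coefficient of $\ell_{M'}$ at $\alpha_j+k\alpha_i$ is $\dim(\operatorname{ad}M_i')^k(M_j')$. So if $\mathcal L(M')$ is finite, every reflection of $M'$ exists. In that case (F2) also gives $\mathcal L(R_i(M'))=s_i\mathcal L(M')$.

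By Lemma 6.2 and induction, $M$ admits all reflections, and every real root at $M$ lies on a line in $\mathcal L(M)$. Real roots are primitive lattice vectors, so there are finitely many of them.

By (F1), $R$ is a free right $E_k$-module, so $E_k$ is left Noetherian. Put $w=s_{i_1}\cdots s_{i_{k-1}}$. Then $w^{-1}\beta_k=\alpha_{i_k}$, while for $j<k$ the root $w^{-1}\beta_j$ is negative and is not a multiple of $\alpha_{i_k}$. Hence some linear form vanishes on $\beta_k$ and is positive on $\beta_1,\dots,\beta_{k-1}$. The components of $E_k$ on which this form is positive span an ideal, and the quotient by this ideal is $\mathcal B(M_{\beta_k})$. ∎

### 6.3. Noetherian Nichols algebras over arbitrary groups

**Theorem 6.4.** *Let $V$ be a semisimple Yetter–Drinfeld module over a group $G$. If $\mathcal B(V)$ is left Noetherian, then $h_{\mathcal B(V)}$ is rational and $\operatorname{GKdim}\mathcal B(V)\in\mathbb N_0$.*

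*Proof.* The augmentation ideal is finitely generated, so $V$ is finite-dimensional. By [SZ] and Section 2.2, it suffices to prove rationality.

The support of $V$ is a finite set stable under conjugation. It generates a normal subgroup whose center has finite index. By Clifford's argument, $V$ is semisimple over this subgroup, and its Nichols algebra is unchanged. So we may assume that $[G:Z(G)]$ is finite. We argue by induction on this index.

By Proposition 6.3 and (F3), we may assume that $V$ is simple. Let $G_1$ be the subgroup generated by its support. If $G_1Z(G)\ne G$, then $[G_1:Z(G_1)]<[G:Z(G)]$, and the induction hypothesis applies to $V$ over $G_1$. Otherwise $V$ remains simple over $G_1$, because $Z(G)$ acts by scalars. We may then replace $G$ by $G_1$.

Now $G$ is generated by the finite conjugacy class of an element $g$, and this class is the support of $V$. If $G$ is finite, Theorem 6.1 applies. Suppose that $G$ is infinite. Its commutator subgroup is finite by Schur's theorem, and its abelianization is generated by $g$. So there is a homomorphism $\deg:G\to\mathbb Z$ with finite kernel and $\deg g=1$.

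Choose $m\geq1$ such that $g^m$ is central, and choose $q\in\mathbb C^\times$ such that $g^m$ acts on $V$ by $q^m$.

If $q$ has finite order $k$, then $V$ is a Yetter–Drinfeld module over the finite group $G/\langle g^{mk}\rangle$, with the same braiding. Theorem 6.1 applies again.

Suppose finally that $q$ has infinite order. Multiplying the action by the character $q^{-\deg}$ gives a Yetter–Drinfeld module over the finite group $G/\langle g^m\rangle$, with braiding $q^{-1}c$. Hence every eigenvalue of the full twist on $V^{\otimes n}$ is $q^{n(n-1)}$ times a root of unity. For $n\ge2$, none of them equals $1$.

The square of the antipode of $T(V)$ acts on $V^{\otimes n}$ as the full twist, and it fixes primitive elements. So $T(V)$ has no nonzero primitive elements of degree at least two, and $\mathcal B(V)=T(V)$. As this algebra is Noetherian, $\dim V=1$ and $h_{\mathcal B(V)}=1/(1-x)$. ∎
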